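\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb,enumerate}
\usepackage[paper=a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bfk}{\mathbf{k}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\hN}{\widehat N}
\newcommand{\hNi}{\widehat N^{\mathrm{int}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
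\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.--}}

\begin{document}

\title[Stabilizers for groups of automorphisms of surfaces]{Stabilizers of points for large groups of automorphisms of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Zilber--Pink type for groups of automorphisms of surfaces. Let $X$ be a K3 surface over a number field, without smooth rational curves or isotrivial genus $1$ fibrations, for instance a Wehler surface of Picard number $3$. We show that there is a curve $Z\subset X$ such that the stabilizer of every point whose $\Aut(X)$-orbit avoids $Z$ is trivial, infinite cyclic, or freely generated by two parabolic automorphisms. On an arbitrary projective surface, we show that the common periodic points of a non-Kummer loxodromic automorphism $f$ and of a second automorphism $g$ lie on a curve which, up to iteration by $f$, is the same for all $g$ in a geometrically finite group.
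\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $\Gamma$ be a group of automorphisms of a complex projective surface $X$. By the Hodge index theorem, $\Gamma$ acts isometrically on a hyperbolic space $\Hyp\subset\NS(X;\R)$. Its elements are called {\bf elliptic}, {\bf parabolic} or {\bf loxodromic} according to this action. We are interested in the stabilizers
\[
\Gamma_x=\{\gamma\in\Gamma\;;\;\gamma(x)=x\},\qquad x\in X(\C).
\]

A count of dimensions suggests what they should be. Away from finitely many curves, the fixed points of a loxodromic automorphism are isolated, so being one of them is a condition of codimension $2$. A parabolic automorphism typically has an iterate that acts by translations along a genus $1$ fibration. The fibers on which this translation has finite order will be called {\bf torsion fibers}, and lying on one of them is a condition of codimension $1$. Leaving aside elements of finite order, we thus expect three kinds of stabilizers:
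\begin{enumerate}[(a)]
\item the trivial group;
\item infinite cyclic groups;
\item groups generated by two parabolic elements, at points where two torsion fibers meet.
\end{enumerate}
Any other stabilizer is an unlikely intersection.

The extreme case is that of a finite orbit, where $\Gamma_x$ has finite index. Over number fields, Cantat and Dujardin~\cite{CD1} proved that a group with both parabolic and loxodromic elements has a Zariski dense set of finite orbits only if it comes from an abelian surface. This is a statement of Manin--Mumford type. Here we address the corresponding problem of Zilber--Pink type, in which all unlikely stabilizers are considered at once. Since $\Gamma_{\gamma(x)}$ is conjugate to $\Gamma_x$, the unlikely points form a $\Gamma$-invariant set, and a single infinite orbit is usually Zariski dense. The question is therefore whether they fail to be Zariski dense \emph{modulo $\Gamma$}.

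\subsection{Main results}
Our main theorem confirms the count of dimensions for a large class of K3 surfaces.

\begin{mthm}\label{mthm:A}
Let $X$ be a K3 surface defined over a number field, with no smooth rational curve and no isotrivial genus $1$ fibration. There is an algebraic curve $Z\subset X$ with the following property. If the $\Aut(X)$-orbit of $x\in X(\C)$ does not meet $Z$, then the stabilizer of $x$ in $\Aut(X)$ is
\begin{enumerate}[\em (a)]
\item trivial, or
\item infinite cyclic, or
\item a free group on two parabolic generators.
\end{enumerate}
\end{mthm}

Thus, \emph{outside the orbit of one curve, a point that is fixed by two non-commuting automorphisms is an intersection point of two torsion fibers}. If $X$ has no genus $1$ fibration, all stabilizers outside the orbit of $Z$ are cyclic. The orbit of a curve always misses a Zariski dense set of algebraic points (Remark~\ref{rem:thin}).

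The second hypothesis follows from the first when the Picard number $\rho$ is odd. Indeed, an isotrivial fibration with irreducible fibers has $j$-invariant $0$, so its Mordell--Weil rank $\rho-2$ is even. In particular, Theorem~\ref{mthm:A} applies to every smooth surface of degree $(2,2,2)$ in $(\P^1)^3$ which is defined over $\overline\Q$ and has Picard number $3$. These are the general Wehler surfaces; see~\cite{BvL} for an example over $\Q$.

Our second result holds on all surfaces, at the price of fixing one loxodromic element. Recall that $f$ is a {\bf Kummer example} if it is obtained from an automorphism of a torus by a finite quotient and blow-ups~\cite{CDu}. We say that $\Gamma$ is {\bf geometrically finite} if its action on $\Hyp$ is (see \S\ref{par:conv}). Schottky groups have this property, and so does the full automorphism group of any projective K3 or Enriques surface~\cite{Ki}.

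\begin{mthm}\label{mthm:B}
Let $X$ be a smooth projective surface and $\Gamma\subset\Aut(X)$ a geometrically finite group, both defined over a number field. Let $f\in\Gamma$ be a loxodromic element which is not a Kummer example. There is an algebraic curve $Z\subset X$ such that, for every $g\in\Gamma$ of infinite order with $g^\Z\cap f^\Z=\{\mathrm{id}\}$,
\[
\Per(f)\cap\Per(g)\subset f^k(Z)\quad\text{for some }k\in\Z .
\]
\end{mthm}

It follows that almost all periodic points of $f$ have a virtually cyclic stabilizer, with a square root saving (Corollary~\ref{cor:count}).

\subsection{Earlier work}
Kawaguchi~\cite{Ka} asked when two given loxodromic automorphisms can have a Zariski dense set of common periodic points. Cantat and Dujardin restated this question, and asked whether parabolic elements are needed in their theorem (see \cite[\S 6.3]{CD1} and \cite[Question 1.18]{CD2}). Theorem~\ref{mthm:B}, applied to a Schottky group $\langle f^n,g^n\rangle$, shows that over number fields both situations force the loxodromic maps to be Kummer examples. The point of our theorems, however, is that the automorphisms are not given in advance and their degrees are unbounded.

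For a given pair of automorphisms of an affine surface, common periodic points were studied by Dujardin and Favre~\cite{DF} and Abboud~\cite{Ab}; see \cite{AZ} for algebraic families of pairs. Corvaja, Tsimerman and Zannier~\cite{CTZ} studied the points which lie on torsion fibers of three given fibrations.

Our starting point is the work of Filip and Tosatti~\cite{FT}. On K3 surfaces without smooth rational curves, they attached currents and heights to all points of $\partial\Hyp$, extending Silverman's canonical heights~\cite{Si2}. We need these objects as adelic metrics, with uniform estimates at all places, so we construct them anew. We also rely on the Kummer rigidity theorem of Cantat and Dupont~\cite{CDu} and on a theorem of DeMarco and Mavraki~\cite{DM} on elliptic surfaces.

\subsection{Proof strategy}
Every point of the limit set $\Lim(\Gamma_x)\subset\partial\Hyp$ carries a nef height which vanishes at $x$, and these heights form a compact family. If $\Gamma_x$ is non-elementary, its limit set contains the vertices of an ideal triangle. Consider a generic sequence of such points $x_n$, with associated triangles.

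Suppose first that the centers of the triangles stay in a compact subset of $\Gamma\backslash\Hyp$. In the limit we get three heights with a common sequence of small points. Their equilibrium measure is not known to be invariant under any automorphism, so measure rigidity, as used in~\cite{CD1}, is not available. Instead, a computation of arithmetic intersection numbers shows that the canonical currents depend \emph{linearly} on their classes along the circle through the three vertices. By Ratner's theorem, this property propagates to a circle through the fixed points of a loxodromic element. We then show that this element is a Kummer example.

Suppose now that the centers escape into a cusp, which corresponds to a genus $1$ fibration. Then the orbit of $x_n$ contains three small points in one fiber, and they almost satisfy a linear relation for the N\'eron--Tate height. Using equidistribution on fiber products, we prove that the fiber is a torsion fiber. So $\Lim(\Gamma_x)$ can only branch at parabolic fixed points of $\Gamma_x$, and a descent argument gives the free product structure.

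\subsection{Organization of the paper}
Section~\ref{sec:heights} constructs the compact family of heights. Section~\ref{sec:kummer} contains a criterion for being a Kummer example. In Section~\ref{sec:triples} we prove Theorem~\ref{mthm:B} and treat triangles with bounded center. Section~\ref{sec:cusp} is devoted to cusps, and Theorem~\ref{mthm:A} is proved in Section~\ref{sec:stab}.

\section{Canonical heights on the limit set}\label{sec:heights}

\subsection{Notation and preliminaries}\label{par:conv}
Let $X$ be a smooth projective surface with $H^1(X,\mathcal O_X)=0$, and set $N=\NS(X;\R)$. Points of $\partial\Hyp$ are isotropic rays in $N$; we denote a class and its ray by the same letter.

Let $\Gamma\subset\Aut(X)$ be non-elementary and geometrically finite. Thus $\Gamma$ is finitely generated, it has finitely many orbits of parabolic fixed points, and these points are the centers of an invariant family of disjoint open horoballs, outside of which $\Gamma$ acts cocompactly on the convex hull of $\Lim(\Gamma)$. We use the following facts from~\cite{C2}.
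\begin{itemize}
\item The action of $\Gamma$ on $\Hyp$ is discrete, with finite kernel.
\item A loxodromic element has finitely many periodic curves. Its other periodic points are isolated.
\item A parabolic fixed point is the class $F$ of a fiber of a genus $1$ fibration $\pi\colon X\to\P^1$. Its stabilizer has a free abelian subgroup $P$ of finite index, which acts by translations on the smooth fibers and on the horospheres, and preserves every component of every fiber.
\end{itemize}
We write $\norm\gamma$ for the operator norm of $\gamma_*$ on $N$. For $o\in\Hyp$ we have $\norm\gamma\asymp e^{d(o,\gamma o)}$. For $p\in P\setminus\{\mathrm{id}\}$ we have $\norm p\asymp|p|^2$, where $|\cdot|$ is any norm on $P\otimes\R$.

We assume that $X$, $\Gamma$ and $\NS(X)$ are defined over a totally imaginary number field $\bfk\subset\C$, which we enlarge when needed. A sequence of algebraic points is {\bf generic} if each proper subvariety contains only finitely many of its terms.

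\subsection{Adelic classes}
We refer to \cite{Z,YZ2} for adelic line bundles. Choose very ample line bundles $L_1,\dots,L_\rho$ whose classes form a basis of $N$. Let $\bar L_i$ be the nef adelic line bundles given by the corresponding embeddings, with Fubini--Study metrics at the infinite places. Set $\bar a_0=\sum\bar L_i$, and let $h_0$ be its height and $\kappa_0$ its curvature form on $X(\C)$.

If $\gamma$ is a generator of $\Gamma$, then $\gamma_*L_i$ is isomorphic to a rational combination of the $L_j$, and the isomorphism is an isometry outside a finite set $S$ of places. The same holds for $\bar F_0=\pi^*\overline{\mathcal O}(1)$, where $\pi$ runs over representatives of the parabolic fixed points. We fix such a set $S$, containing the infinite places. Let $\cB$ be the quotient of $\bigoplus_{v\in S}C^0(X_v^{\mathrm{an}})$ by the families of constants of arithmetic degree $0$, and set
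\[
\hN=\R\bar L_1\oplus\dots\oplus\R\bar L_\rho\oplus\cB .
\]
This is a Banach space on which $\Gamma$ acts linearly, and the action on $\cB$ is isometric. An element $\bar a\in\hN$ has a class $a\in N$, a height $h_{\bar a}$, and a curvature current $T_{\bar a}$ on $X(\C)$ with continuous potentials. We have $h_{\gamma_*\bar a}\circ\gamma=h_{\bar a}$ and
\begin{equation}\label{eq:height}
|h_{\bar a}|\leq C\norm{\bar a}(1+h_0).
\end{equation}

Let $\hN^+$ be the closed cone generated by the nef adelic $\Q$-line bundles in $\hN$, and let $\hNi$ be its linear span. Adding a suitable positive combination of the $\bar L_i$ to an element of $\hN^+$ gives a nef adelic $\Q$-line bundle. Hence arithmetic intersection numbers are defined on $\hNi$ by linearity. For $\bar a,\bar b\in\hN^+$ and $w\in\cB\cap\hNi$ we have $|\bar a\,\bar b\,w|\leq C(a\cdot b)\norm w$. Applying this to each factor in turn gives
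\begin{equation}\label{eq:cont}
|\bar a\,\bar b\,\bar c|\leq C\norm{\bar a}\norm{\bar b}\norm{\bar c}\qquad(\bar a,\bar b\in\hN^+,\ \bar c\in\hNi).
\end{equation}
In particular, the intersection product is continuous on $\hN^+$.

For $w\in\cB\cap\hNi$ and $\bar a\in\hN^+$, the number $-w^2\bar a$ is a sum of local terms. All of them are non-negative, by the local Hodge index theorem of Yuan and Zhang~\cite[Thm. 2.1]{YZ1}. Keeping only the place $\bfk\subset\C$ we get, for some $c_0>0$,
\begin{equation}\label{eq:hodge}
-w^2\,\bar a\;\geq\;c_0\int_{X(\C)}dw\wedge d^cw\wedge T_{\bar a}\;\geq\;0 .
\end{equation}

\subsection{Arithmetic equidistribution}
We need Yuan's theorem~\cite{Y} for limits of line bundles. This kind of extension is well known (compare \cite{Ku,DM,YZ2}), and we include the short proof.

\begin{lem}\label{lem:equi}
Let $Y$ be a smooth projective variety of dimension $e$ over $\bfk$, with an ample class $H$, and let $(y_n)$ be a generic sequence of bounded height. For $j\geq1$, let $\bar M_j$ be a nef adelic $\Q$-line bundle on a birational model $Y_j\to Y$. Assume that
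\[
\sup_j M_j\cdot H^{e-1}<\infty,\qquad \inf_j M_j^e>0,\qquad \e_j:=\limsup_n h_{\bar M_j}(y_n)\longrightarrow0 .
\]
Then $\lim_n h_{\bar E}(y_n)=\lim_j \bar M_j^e\bar E/M_j^e$ for every integrable adelic line bundle $\bar E$ on $Y$. In particular, the Galois orbits of the $y_n$ equidistribute in $Y(\C)$ towards $\lim_j c_1(\bar M_j)^e/M_j^e$.
\end{lem}

\begin{proof}
Write $\bar E=\bar E_1-\bar E_2$ with $\bar E_i$ nef. The numbers $(M_j+E_1+E_2)^e$ are bounded, by the Khovanskii--Teissier inequalities. By Zhang's inequality for the essential minimum, so are the numbers $(\bar M_j+\bar E_1+\bar E_2)^{e+1}$. Hence all mixed arithmetic intersections of these three bundles are bounded.

Subtracting from $\bar E$ the bounded constant $c_j=\bar M_j^e\bar E/M_j^e$, we arrange that $\bar M_j^e\bar E=0$. For small $s,\delta>0$, Yuan's inequality $\widehat{\mathrm{vol}}(\bar A-\bar B)\geq\bar A^{e+1}-(e+1)\bar A^e\bar B$ for nef bundles gives
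\[
\widehat{\mathrm{vol}}(\bar M_j\pm s\bar E+\delta)\geq(e+1)\,\delta\, M_j^e-C(s^2+s\delta),
\]
with $C$ independent of $j$. This is positive for $\delta=C's^2$, and then the corresponding height is non-negative on a Zariski open set. For the original $\bar E$, this means that $\limsup_n|h_{\bar E}(y_n)-c_j|\leq\e_j/s+C's$. Let $j\to\infty$, and then $s\to0$.
\end{proof}

By approximation, the lemma remains true when the $\bar M_j$ involve pull-backs of elements of $\hN^+$ under morphisms $Y\to X$.

\subsection{Parabolic subgroups}
Let $\pi$, $F$ and $P$ be as in \S\ref{par:conv}.

\begin{lem}\label{lem:parabolic}
There is a finite dimensional subspace $U\subset\hN$ such that, as $p\to\infty$ in $P$, the vector $p_*\bar a$ has norm $O(|p|^2)$ and lies at distance $o(|p|^2)$ from $U$, uniformly for $\norm{\bar a}\leq1$.
\end{lem}

\begin{proof}
Let $E\subset N$ be the orthogonal complement of the components of the fibers. For $g\in P$, the map $g_*-\mathrm{id}$ sends $N$ into $E$. It sends $E$ into $\R F$, because translations act trivially on the Jacobian of the generic fiber. Fix $g\in P$ and a lift $\bar\alpha$ of a rational class $\alpha\in E$, and write
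\[
g_*\bar\alpha-\bar\alpha=c\bar F_0+u,\qquad u\in\cB .
\]
We claim that, at each place $v\in S$, the averages $u_n=\frac1n\sum_{i<n}u\circ g^{-i}$ converge uniformly to a function which is constant on the fibers of $\pi$.

Let $t$ be a point of $\P^{1,\mathrm{an}}_v$. Extend the scalars of the fiber $X_t$ to a complete algebraically closed field, and let $C$ be the normalization of one of its components. Since $\alpha$ has degree $0$ on $C$, it has a canonical (N\'eron) metric on $C$, which is unique and functorial up to a constant~\cite[\S 9.5]{BG}. Hence $u=w\circ g^{-1}-w+c_C$ on $C$, for a bounded function $w$ and a constant $c_C$. As $X_t$ is connected, the constants $c_C$ are all equal. So the oscillation $o_n(t)$ of $u_n$ on $X_t$ tends to $0$.

The functions $o_n$ are upper semi-continuous on a compact space, and the sequence $(no_n)$ is subadditive. Dini's theorem applied to $(o_{2^k})$, together with subadditivity, shows that $o_n\to0$ uniformly. Since $|u_{nm}-u_n|\leq\sup o_n$, the claim follows.

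Thus $g^n_*\bar\alpha=\bar\alpha+n\,\bar\ell(g,\alpha)+o(|n|)$, where $\bar\ell(g,\alpha)$ is $P$-invariant and the error lies in $\cB$. Let $U$ be spanned by the $\bar\ell(g,\alpha)$, for $g$ in a basis of $P$ and $\alpha$ in a basis of $E$. As $P$ acts isometrically on $\cB$, the vector $p_*\bar\alpha$ has norm $O(|p|)$ and lies at distance $o(|p|)$ from $U$, uniformly for bounded $\bar\alpha$ with class in $E$. Finally, write $p=g_1\cdots g_m$ as a word of length $m\asymp|p|$, and apply this estimate to each term of
\[
p_*\bar a-\bar a=\sum_{i=1}^m(g_1\cdots g_{i-1})_*(g_{i*}\bar a-\bar a).\qedhere
\]
\end{proof}

\subsection{Compactness}
Let $\cK\subset\hN^+$ be the set of cluster values of $\gamma_*\bar a_0/(\gamma_*a_0\cdot a_0)$ as $\gamma\to\infty$ in $\Gamma$. The cone $\R_+\cK$ is $\Gamma$-invariant.

\begin{pro}\label{pro:compact}
\begin{enumerate}[\em (1)]
\item The set $\cK$ is compact.
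\item If $\bar\theta\in\cK$, then $\bar\theta^2\,\bar b=0$ for all $\bar b\in\hNi$.
\item Every $\theta\in\Lim(\Gamma)$ has a lift $\bar\theta\in\cK$. If $x\in X(\overline\bfk)$ and $\theta\in\Lim(\Gamma_x)$, there is such a lift with $h_{\bar\theta}(x)=0$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix $o$ in the convex hull of $\Lim(\Gamma)$, outside the horoballs. Given $\gamma$, subdivide the segment $[o,\gamma o]$ as follows: advance by a distance $1$, continue to the exit point if this leads into a horoball, and repeat. All subdivision points are at a bounded distance from $\Gamma o$. This gives a factorization $\gamma=s_1\cdots s_m$ such that, with $\gamma_i=s_1\cdots s_{i-1}$ and $\gamma_i'=s_{i+1}\cdots s_m$,
\[
\norm{\gamma_i}\,\norm{s_i}\,\norm{\gamma'_i}\asymp\norm\gamma\qquad\text{and}\qquad\norm{\gamma_i}\geq c\,e^i .
\]
Each $s_i$ has the form $\delta p\delta'$, where $\delta,\delta'$ lie in a fixed finite set and $p$ is trivial or lies in one of finitely many groups $P$.

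Let $\iota\colon N\to\hN$ be the section given by the $\bar L_i$, and let $c(\gamma)=\gamma_*\iota-\iota\gamma_*\in\mathrm{Hom}(N,\cB)$. By Lemma~\ref{lem:parabolic}, the operators $c(s_i)/\norm{s_i}$ stay in a fixed compact set. We have
\[
\frac{c(\gamma)}{\norm\gamma}=\sum_{i=1}^m\frac{\gamma_{i*}\circ c(s_i)\circ\gamma'_{i*}}{\norm\gamma},
\]
and the $i$-th term is $O(\norm{\gamma_i}^{-1})$. The terms with $\norm{\gamma_i}\geq R$ contribute $O(R^{-1}\log R)$. The other terms are bounded in number and stay in a compact set, since for them $\gamma_i$ takes finitely many values. Hence the operators $c(\gamma)/\norm\gamma$ form a relatively compact set. This proves (1) and the first part of (3). It also shows that $\gamma_*$ has norm $O(\norm\gamma)$ on $\hN$.

By~\eqref{eq:cont}, we then have $(\gamma_*\bar a_0)^2\,\bar b=\bar a_0^2\,\gamma^*\bar b=O(\norm\gamma)$. Dividing by $\norm\gamma^2$ gives (2). For the second part of (3), note that $h_{\gamma_*\bar a_0}(x)=h_0(x)$ when $\gamma\in\Gamma_x$.
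\end{proof}

\section{A criterion for Kummer examples}\label{sec:kummer}

Let $f$ be a loxodromic automorphism of a complex projective surface. Let $\theta^\pm$ be nef classes with $f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$, $\lambda>1$, and $\theta^+\cdot\theta^-=1$. Each of them contains a unique closed positive current $T^\pm$. These currents have continuous potentials, and $\mu_f=T^+\wedge T^-$ is the measure of maximal entropy. Being ergodic, it is either singular or absolutely continuous. In the second case, \emph{$f$ is a Kummer example}: this is the Main Theorem of~\cite{CDu}.

Let $\sigma$ be a positive measure with respect to which the currents $T^\pm$ have densities $t^\pm$. These are measurable fields of semi-positive $(1,1)$-forms.

\begin{lem}\label{lem:transverse}
At $\sigma$-almost every point where $t^+\neq0$ and $t^-\neq0$, the form $t^++t^-$ is positive definite.
\end{lem}

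\begin{proof}
We use the laminar structure of $T^\pm$ (see \cite{BLS,C1,Du}, and \cite{CDu} for a summary). In a suitable bidisk there are non-zero currents $S^\pm\leq T^\pm$ with the following properties. The current $S^+$ is an average of disjoint vertical graphs contained in stable manifolds, and $S^-$ is an average of disjoint horizontal graphs contained in unstable manifolds. Every vertical graph meets every horizontal one. These stable and unstable manifolds are injectively immersed copies of $\C$. Finally, for a suitable cut-off function $\chi$, the currents $\lambda^{-n}(f^{\pm n})^*(\chi S^\pm)\leq T^\pm$ converge to a positive multiple of $T^\pm$.

By the last property, a Borel set which is negligible for all the $(f^{\pm n})^*S^\pm$ is negligible for $T^\pm$. So it suffices to show that, for given $n$ and $m$, the set of points where the laminations of $(f^n)^*S^+$ and $(f^{-m})^*S^-$ are tangent has zero area on each leaf $L$ of the first one. If $L$ has an isolated tangency with a leaf of the second lamination, then it is locally transverse to all nearby leaves~\cite[Lem. 6.4]{BLS}. The tangencies on $L$ are therefore countable, unless a stable manifold $W^s$ and an unstable manifold $W^u$ share a disk.

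In that case, $W^s$ and $W^u$ are open subsets of one connected immersed Riemann surface, obtained by analytic continuation of the disk. Since it contains a copy of $\C$, this Riemann surface is $\C$ or $\P^1$. So $W^u\setminus W^s$ has at most one point. Now $T^+$ has zero slice on $W^s$, while its slice on $W^u$ is non-zero and has no atom. This is a contradiction.
\end{proof}

\begin{pro}\label{pro:criterion}
Let $V\subset N$ be a subspace, and let $a\mapsto T_a$ be a linear map from $V$ to closed currents with continuous potentials, such that $[T_a]=a$. Suppose that the cone $\mathcal C=\{a\in V\;;\;T_a\geq0\}$ spans $V$ and contains $\theta^+$ and $\theta^-$. Suppose also that there is a class $\alpha\neq0$, orthogonal to $\theta^+$ and $\theta^-$, such that
\[
\alpha\in\overline{\mathcal C+\R\theta^+}\;\cap\;\overline{\mathcal C+\R\theta^-}.
\]
Then $f$ is a Kummer example.
\end{pro}

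\begin{proof}
By uniqueness, $T_{\theta^\pm}=T^\pm$. Choose $\sigma$ so that all the $T_a$ have densities $t_a$, depending linearly on $a$. At almost every point, $t_a\geq0$ for all $a\in\mathcal C$. By the hypothesis on $\alpha$, we get $t_\alpha\geq0$ wherever $t^+=0$ or $t^-=0$. But $\alpha^2<0$, so $T_\alpha$ cannot be a positive current with continuous potentials. Hence the set where both $t^+$ and $t^-$ are non-zero has positive measure. On this set, the closed current $T=T^++T^-$ has a positive definite density, by Lemma~\ref{lem:transverse}.

We now apply the theorem of De Philippis and Rindler~\cite[Thm. 1.1]{DR} to the equation $dT=0$. It says that at almost every point, the density $\eta$ of the singular part of $T$ satisfies $\xi\wedge\eta=0$ for some real covector $\xi\neq0$. Such a form satisfies $\eta\wedge\eta=0$. So the absolutely continuous part $T_{\mathrm{ac}}$ is positive definite on a set of positive volume. Local regularization and Fatou's lemma give $2\mu_f=T\wedge T\geq T_{\mathrm{ac}}\wedge T_{\mathrm{ac}}$. Thus $\mu_f$ is not singular.
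\end{proof}

\section{Unlikely intersections for triples of limit points}\label{sec:triples}

\subsection{Small classes}
We return to the setting of Section~\ref{sec:heights}.

\begin{lem}\label{lem:small}
Let $(x_n)$ be a generic sequence. For $1\leq i\leq r$, let $\bar\theta_{i,n}\to\bar\theta_i$ be a convergent sequence in $\hN^+$ such that $h_{\bar\theta_{i,n}}(x_n)=0$. Assume that $\theta_1\cdot\theta_2>0$.
\begin{enumerate}[\em (1)]
\item The sequence $(x_n)$ has bounded height, the limit $h_\infty(\bar b)=\lim h_{\bar b}(x_n)$ exists for every $\bar b\in\hNi$, and $h_\infty(\bar\theta_i)=0$.
\item Let $\widehat V$ be the span of the cone $\{\bar a\in\hN^+\;;\;h_\infty(\bar a)=0\}$. Then
\begin{equation}\label{eq:small}
\bar a\,\bar a'\,\bar b=(a\cdot a')\,h_\infty(\bar b)\qquad(\bar a,\bar a'\in\widehat V,\ \bar b\in\hNi).
\end{equation}
\item For $\bar a\in\widehat V$, the current $T_{\bar a}$ depends only on the class $a$.
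\end{enumerate}
\end{lem}

\begin{proof}
The class $\theta_1+\theta_2$ is big, so $h_0\leq C(1+h_{\bar\theta_1+\bar\theta_2})$ on a Zariski open set. By~\eqref{eq:height}, we have $h_{\bar\theta_i}(x_n)=o(1+h_0(x_n))$. Hence $h_0(x_n)$ is bounded and $h_{\bar\theta_i}(x_n)\to0$. Lemma~\ref{lem:equi} shows that $h_\infty$ exists, and gives~\eqref{eq:small} when $\bar a=\bar a'$ lies in the cone and $a^2>0$. Assertion (2) follows by polarization. Finally, if $w\in\widehat V\cap\cB$, then $w^2\bar a_0=0$ by~\eqref{eq:small}, so $w$ is constant on $X(\C)$ by~\eqref{eq:hodge}.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:B}}
We may assume that $\Gamma$ is non-elementary. As $f$ is not a Kummer example, $X$ is not a blow-up of an abelian surface. Hence $H^1(X,\mathcal O_X)=0$, by~\cite[Thm. 10.1]{C2}.

Let $Q$ be a compact subset of $\partial\Hyp\setminus\{\theta^+,\theta^-\}$ whose $f$-iterates cover $\partial\Hyp\setminus\{\theta^+,\theta^-\}$. Let $Z$ be the Zariski closure of
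\[
\{x\in\Per(f)\;;\;\Lim(\Gamma_x)\cap Q\neq\emptyset\}.
\]
If $g$ is as in the theorem, then by discreteness $\Lim(g^\Z)$ is disjoint from $\{\theta^+,\theta^-\}$, so it meets some $f^k_*(Q)$. Then $\Per(f)\cap\Per(g)\subset f^k(Z)$. It remains to show that $Z\neq X$.

Otherwise, there is a generic sequence $(x_n)$ of algebraic $f$-periodic points, with limit points $\xi_n\in\Lim(\Gamma_{x_n})\cap Q$. By Proposition~\ref{pro:compact}, we may assume that $\xi_n$ has a lift $\bar\xi_n\in\cK$ whose height vanishes at $x_n$, and that $\bar\xi_n\to\bar\xi$. Since $f$ acts isometrically on $\cB$, the vectors $\lambda^{-n}(f^{\pm n})^*\bar a_0$ converge. This gives eigenvectors $\bar\theta^\pm\in\hN^+$ above $\theta^\pm$, whose heights vanish on $\Per(f)$.

Apply Lemma~\ref{lem:small} to $\bar\theta^+$, $\bar\theta^-$ and $\bar\xi$. The linear form $h_\infty(\bar b)=\bar\theta^+\bar\theta^-\bar b$ is $f$-invariant, so it vanishes on all the $(f^k)^*\bar\xi$. We thus get a linear family of currents $T_a$ whose cone of positivity contains $\theta^\pm$ and all the classes
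\[
(f^k)^*\xi=c_+\lambda^k\,\theta^++c_-\lambda^{-k}\,\theta^-+(f^k)^*\alpha,\qquad \alpha\perp\theta^\pm .
\]
Here $\alpha\neq0$, because $\xi$ is isotropic and lies in $Q$. On the orthogonal complement of $\theta^\pm$, the map $f^*$ is a Euclidean isometry. So $(f^k)^*\alpha$ accumulates at $\alpha$ both as $k\to+\infty$ and as $k\to-\infty$. By Proposition~\ref{pro:criterion}, $f$ is a Kummer example, a contradiction.\qed

\begin{cor}\label{cor:count}
Under the assumptions of Theorem~\ref{mthm:B}, consider the fixed points of $f^n$ outside the periodic curves of $f$. At most $O(n\lambda^{n/2})$ of them have a stabilizer in $\Gamma$ which is not virtually cyclic.
\end{cor}

For comparison, the total number of these points is of the order of $\lambda^n$ (see~\cite{C2}).

\begin{proof}
The $f$-orbit of such a point meets a non-periodic component $C$ of the curve $Z$. The restrictions of $f^{\lceil n/2\rceil}$ and $f^{-\lfloor n/2\rfloor}$ to $C$ are distinct maps of degree $O(\lambda^{n/2})$, so they agree at $O(\lambda^{n/2})$ points.
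\end{proof}

\subsection{Compact families of triples}
From now on, $X$ is a K3 surface over a number field with no smooth rational curve, $\rho\geq3$, and $\Gamma=\Aut(X)$. Every class of the positive cone is then ample, and $\Gamma$ acts on $\Hyp$ as an arithmetic lattice~\cite[Chaps. 8 and 15]{Hu}. Its parabolic fixed points are the rational points of $\partial\Hyp$, and all other points of $\partial\Hyp$ are conical limit points. The group $\Gamma$ is defined over a number field~\cite[\S 6.2]{CD1}. None of its loxodromic elements is a Kummer example, since Kummer surfaces contain smooth rational curves.

\begin{thm}\label{thm:thick}
Let $\mathcal T$ be a compact set of triples of distinct points of $\partial\Hyp$. The set of points $x\in X(\C)$ such that $\Lim(\Gamma_x)$ contains a triple of $\mathcal T$ is not Zariski dense.
\end{thm}

\begin{proof}
Such points are algebraic, because they are fixed by loxodromic elements and these have no periodic curves. Suppose that they are Zariski dense. By Proposition~\ref{pro:compact}, Lemma~\ref{lem:small} applies to a generic sequence and to elements $\bar\theta_1,\bar\theta_2,\bar\theta_3$ of $\cK$ with distinct classes. These classes span a subspace $V\subset N$ of signature $(1,2)$. For $a\in V$, let $\bar a$ be its lift to the span of the $\bar\theta_i$.

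\step{1} \emph{Let $\theta\in V$ be an irrational point of $\partial\Hyp$, with $\theta\cdot a_0=1$. If $\bar\eta\in\cK$ has class $\theta$, then $T_{\bar\eta}=T_{\bar\theta}$.}

Set $w=\bar\theta-\bar\eta\in\cB$. For every $\bar b\in\hNi$, we have $\bar\theta^2\bar b=0$ by~\eqref{eq:small} and $\bar\eta^2\bar b=0$ by Proposition~\ref{pro:compact}. Therefore
\[
w^2\bar\eta=\bar\theta^2\bar\eta-2\,\bar\theta\,\bar\eta^2+\bar\eta^3=0 .
\]
By~\eqref{eq:hodge} and the Cauchy--Schwarz inequality, $w\,u\,\bar\eta=0$ for all $u\in\cB\cap\hNi$. It follows that
\[
w^2u=\bar\theta^2u-\bar\eta^2u-2\,w\,u\,\bar\eta=0 .
\]
So $\bar b\mapsto-w^2\bar b$ factors through a linear form on $N$. This form is non-negative on the isotropic cone, because every point of $\partial\Hyp$ lifts to $\cK$, and it vanishes at $\theta$. Hence $-w^2\bar b=c\,(\theta\cdot b)$ for some $c\geq0$.

As $\theta$ is conical, there are $\gamma_n\in\Gamma$ with $\theta\cdot\gamma_{n*}a_0\to0$. Then~\eqref{eq:hodge} gives
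\[
\int d(w\circ\gamma_n)\wedge d^c(w\circ\gamma_n)\wedge\kappa_0=\int dw\wedge d^cw\wedge\gamma_{n*}\kappa_0\longrightarrow0 .
\]
By the Poincar\'e inequality, the variance of $w\circ\gamma_n$ for the canonical volume form tends to $0$. Since this volume form is $\Gamma$-invariant, $w$ is constant on $X(\C)$.

\step{2} \emph{Conclusion.}

Call a subspace $V'\subset N$ of signature $(1,2)$ \emph{linear} if there is a linear map $a\mapsto T_a$ on $V'$ with $[T_a]=a$, such that $T_\theta$ is the curvature of an element of $\cK$ for every isotropic $\theta\in V'$ with $\theta\cdot a_0=1$. Since $\cK$ is compact, Step~1 shows that $V$ is linear. For the same reason, the set of linear subspaces is closed. It is also $\Gamma$-invariant.

By Ratner's orbit closure theorem~\cite{Ra}, applied to $\mathsf{SO}^+(V)$ as in~\cite{Sha}, there is a subspace $W\supset V$ with two properties: its stabilizer in $\Gamma$ acts on $W$ as a lattice, and the closure of the $\Gamma$-orbit of $V$ contains all subspaces of $W$ of signature $(1,2)$. So some linear subspace $V'$ contains the fixed points $\theta^\pm$ of a loxodromic $f\in\Gamma$. Choose $\alpha\in V'$ orthogonal to $\theta^\pm$, with $\alpha^2=-2$. The classes $s\theta^++s^{-1}\theta^-+\alpha$ are isotropic for all $s>0$, so their currents are positive. By Proposition~\ref{pro:criterion}, $f$ is a Kummer example, which is impossible.
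\end{proof}

\section{Small points on the fibers of a genus 1 fibration}\label{sec:cusp}

\subsection{Preliminaries}\label{par:fib}
In this section and the next, $X$ is as in Theorem~\ref{mthm:A}, with $\rho\geq3$. Let $\pi\colon X\to B=\P^1$ be a genus $1$ fibration, with fiber class $F$ and set of regular values $B^\circ$. Its fibers are reduced and irreducible. Let $J\to B$ be the Jacobian fibration; $J$ is a K3 surface with the same fibers. Its group of sections $P$ is free abelian, acts on $X$ by translations, and has finite index in the stabilizer of $F$ (see \cite[Chap. 11]{Hu}).

Restriction to the generic fiber identifies $F^\perp/\R F$ with $P_\R=P\otimes\R$. Hence $\partial\Hyp\setminus\{F\}$, viewed as the set of isotropic classes with $\xi\cdot F=1$, is an affine space under $P_\R$. It carries the Euclidean metric
\begin{equation}\label{eq:dF}
d_F(\xi,\xi')^2=\frac{\xi\cdot\xi'}{(\xi\cdot F)(\xi'\cdot F)},
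\end{equation}
and we let $|p|$ be the corresponding norm on $P_\R$.

For $t\in B^\circ(\overline\bfk)$, let $|z|_t^2$ be the N\'eron--Tate height on $J_t(\overline\bfk)\otimes\R$. If $\wp\colon J\dashrightarrow\P^1$ is a Weierstrass $x$-coordinate, then with a suitable normalization~\cite{Si1},
\begin{equation}\label{eq:NT}
|z|_t^2=h(\wp(z))+O(1+h(t))
\end{equation}
outside finitely many fibers. We shall use the following form of \cite[Thm. 1.1]{DM}.

\begin{thm}[DeMarco--Mavraki]\label{thm:DM}
Let $u,u'\in P_\R$. If $|u(t_n)|_{t_n}$ and $|u'(t_n)|_{t_n}$ tend to $0$ along a generic sequence $(t_n)$, then $u$ and $u'$ are linearly dependent.
\end{thm}

Since the $j$-invariant is not constant, $\pi$ has a nodal fiber $X_{t_0}$. There is a coordinate $q$ at $t_0$ such that $X_t\simeq\C^*/q^\Z$ for $t$ near $t_0$.

\subsection{Slices}
Let $T$ be a closed positive current on $X$ with continuous potentials and $[T]\cdot F=1$. Its slices $\nu_t=T\wedge[X_t]$ are probability measures without atoms, and they depend continuously on $t\in B$. In particular, they give little mass to a small neighborhood of the node of $X_{t_0}$. So there is an annulus $K=\{R^{-1}\leq|w|\leq R\}\subset\C^*$ such that
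\begin{equation}\label{eq:tight}
\nu_t(K)\geq 9/10\quad\text{for $t$ close to $t_0$}.
\end{equation}
On the other hand, the Haar measure of $K$ in $\C^*/q^\Z$ tends to $0$. We view $H^1(X_t;\Z)$ as the group of characters of $J_t$, so that the Fourier coefficients of $\nu_t$ are defined up to a phase.

\begin{lem}\label{lem:fourier}
Let $\Lambda_t\subset H^1(X_t;\Z)$ be a local system of subgroups over a Zariski open subset of $B^\circ$. If the Fourier transform of $\nu_t$ is supported on $\Lambda_t$ for all $t$, then $\Lambda_t=H^1(X_t;\Z)$.
\end{lem}

\begin{proof}
The image of the monodromy group in $\mathsf{PSL}_2(\Z)$ has finite index, and $B$ maps onto the corresponding compactified modular curve. All poles of $j$ are simple, so all cusps have width $1$. Thus this group contains every conjugate of the standard unipotent element, and it is all of $\mathsf{PSL}_2(\Z)$. A proper invariant subgroup of $H^1(X_t;\Z)$ is therefore contained in $mH^1(X_t;\Z)$ for some $m\geq2$. If $\Lambda_t$ were proper, $\nu_t$ would be invariant under multiplication by $q^{1/m}$. For small $q$ this moves $K$ off itself, contradicting~\eqref{eq:tight}.
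\end{proof}

\subsection{Betti forms}
Over $B^\circ$, let $\omega$ be the Betti form of $J$. In flat real coordinates $(b_1,b_2)$ on the fibers, it is $db_1\wedge db_2$. An element $u\in P_\R$ defines a real analytic semi-positive form $\beta_u=u^*\omega$ on $B^\circ$ (see~\cite{DM}).

\begin{lem}\label{lem:betti}
Let $p_n\to\infty$ in $P$, with $p_n/|p_n|\to u$. Let $(\bar\theta_n)$ be a bounded sequence in $\hN^+$ with $\theta_n\cdot F=1$.
\begin{enumerate}[\em (1)]
\item A subsequence of $|p_n|^{-2}p_{n*}\bar\theta_n$ converges to an element $\bar F\in\hN^+$. Its class is a positive multiple of $F$, and its curvature is $\pi^*\beta_u$. The measure $\beta_u$ has full support.
\item As $q\to0$, the density of $\beta_u$ is equivalent to $c\,|q|^{a}\,|\log|q||^{-e}$, with $c>0$, $a\in\Z$ and $e\in\{1,3\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Convergence of a subsequence follows from Lemma~\ref{lem:parabolic}. Over a small disk in $B^\circ$, each $L_i$ is a multiple of a local section. So its curvature is a multiple of a translate of $\omega$, up to $dd^c$ of a smooth function. Bounded potentials disappear in the limit, and $|p_n|^{-2}p_{n*}\omega\to\pi^*\beta_u$. Since $T_{\bar F}$ has continuous potentials, it does not charge the singular fibers. Hence $\beta_u\neq0$, and (1) follows by analyticity.

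Near $t_0$, a section is given by a non-vanishing holomorphic function $w(q)$. So $u$ is given by a holomorphic function $\varphi(q)$, which is a real combination of logarithms of such functions. With $L=-\log|q|$, the density of $\beta_u$ is proportional to
\[
\frac{|q\varphi'(q)+L^{-1}\mathrm{Re}\,\varphi(q)|^2}{L\,|q|^2}.
\]
This gives $e=3$ if $\mathrm{Re}\,\varphi(0)\neq0$, and $e=1$ otherwise.
\end{proof}

We call such an element $\bar F$ a {\bf Betti class}.

\subsection{A formula for geometric heights}
Let $Y$ be a smooth projective surface with a morphism onto $B$, and let $A$ be a nef class on $Y$ with $A\cdot F=1$. Giving weight $A\cdot D$ to each prime divisor $D$ defines a product formula on $\C(Y)$. Let $\norm\cdot_A^2$ be the associated N\'eron--Tate height on $J(\C(Y))\otimes\R$, normalized as in~\cite{Shi}. It is a semi-positive quadratic form, and it depends linearly on $A$.

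Let $X'$ be either $X$ or $J$, and let $\phi\colon Y\dashrightarrow X'$ be a dominant rational map over $B$. We view $\phi$ as a $\C(Y)$-point of the generic fiber. For $a\in\NS(X';\R)$ with $a\cdot F=1$, the difference $\phi-a$ defines an element of $J(\C(Y))\otimes\R$.

\begin{lem}\label{lem:variance}
Assume that $A\cdot D=0$ for every curve $D$ which $\phi$ maps to a singular point of a fiber. Then, with $b=\phi_*A$,
\[
\norm{\phi-a}_A^2=2+b^2-(a-b)^2 .
\]
In particular, the minimum over $a$ is attained at $a=b$, and it equals $2+b^2\geq2$.
\end{lem}

\begin{proof}
Drop the normalization of $A$ for a moment, and let $A$ be the class of a general very ample curve $C$. Then $\phi$ defines a section $\Sigma$ of $X'\times_BC\to C$. Suppose that $\phi(C)$ avoids the singular points of the fibers. Since $K_{X'/B}=2F$, we get $\Sigma^2=-2F\cdot A$. The fibers are irreducible, so by~\cite{Shi} the height of $\phi-a$ is
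\[
-(\Sigma-a)^2=(2-a^2)\,F\cdot A+2\,a\cdot\phi_*A .
\]
In general, each point where $C$ meets a curve $D$ as in the statement adds a local correction which depends only on $D$. So this formula holds up to a term $\sum c_D\,A\cdot D$. By linearity, the same is true for every nef class $A$, and under our assumption the extra term vanishes. Finally, $(a-b)^2\leq0$ because $(a-b)\cdot F=0$, and $b^2\geq0$ because $b$ is nef.
\end{proof}

\subsection{Linear relations between small points}
The next proposition is the main result of this section.

\begin{pro}\label{pro:fiber}
Let $r\in\{2,3\}$. For $1\leq i\leq r$, let $\bar\theta_i\in\hN^+$ satisfy $\theta_i^2=0$ and $\theta_i\cdot F=1$, and let $(x_{i,n})$ be a generic sequence of bounded height. Assume that:
\begin{enumerate}[\em (i)]
\item the points $x_{1,n},\dots,x_{r,n}$ lie in the same fiber $X_{t_n}$;
\item $h_{\bar\theta_i}(x_{i,n})\to0$ for each $i$, and $h_{\bar F}(x_{1,n})\to0$ for some Betti class $\bar F$;
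\item there are non-zero real numbers $m_i$ with $\sum m_i=0$, and $v\in P_\R$, such that $\left|\sum_i m_ix_{i,n}-v(t_n)\right|_{t_n}\to0$.
\end{enumerate}
Then there is $p\in P$ such that $\theta_2=p_*\theta_1$ and $x_{2,n}=p(x_{1,n})$ for infinitely many $n$.
\end{pro}

\begin{proof}
After extraction, the sequence $y_n=(x_{1,n},\dots,x_{r,n})$ is generic in an irreducible subvariety of $X\times_B\dots\times_BX$. Let $Y$ be a desingularization of it, of dimension $d+1$. The projections $\phi_i\colon Y\to X$ are dominant. We work over a Zariski open set $B'\subset B^\circ$ above which $Y\to B$ is smooth, and we shrink $B'$ when needed. The fibers $Y_t$ may be disconnected, but the monodromy permutes their components transitively.

Let $\nu_{i,t}$ be the slices of $T_{\bar\theta_i}$, and normalize $T_{\bar F}=\pi^*\beta$ so that $\beta$ has mass $1$. Let $dz$ be a holomorphic form on $X_t$ whose area form $|dz|^2$ has mass $1$, and set
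\[
\ell=\sum_i m_i\,\phi_i^*dz\in H^0(Y_t,\Omega^1).
\]
The form $\ell$ comes from a flat homomorphism $H_1(Y_t;\R)\to H_1(X_t;\R)$. So if it vanishes on one component of one fiber, it vanishes identically.

\step{1} \emph{Equidistribution.}

Choose integers $m_{i,j}$ and sections $v_j\in P$ such that $\sum_im_{i,j}=0$, $m_{i,j}/j\to m_i$ and $v_j/j\to v$. Set
\[
\psi_j=\sum_i m_{i,j}\phi_i-v_j\colon Y\dashrightarrow J,\qquad \bar E_j=j^{-2}(\wp\circ\psi_j)^*\overline{\mathcal O}(1).
\]
Then $\bar E_j$ is nef on a birational model of $Y$. By (iii) and~\eqref{eq:NT}, $\limsup_nh_{\bar E_j}(y_n)$ tends to $0$ as $j\to\infty$. The degrees of the $E_j$ are bounded, by the analogue of~\eqref{eq:NT} over $\C(Y)$. On each $Y_t$, the curvature of $\bar E_j$ converges to $2|\ell|^2$, with uniform convergence of local potentials.

Apply Lemma~\ref{lem:equi} to $s_0\phi_1^*\bar F+\sum s_i\phi_i^*\bar\theta_i+s\bar E_j$, for positive rational weights $s_0,s_i,s$. The Galois orbits of the $y_n$ equidistribute towards a measure $\mu$, which does not depend on the weights. Expanding in the weights, we see that each mixed product of the curvatures is (in the limit) a multiple of $\mu$.

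The products containing $\pi^*\beta$ show that $\mu=\int\mu_t\,d\beta(t)$, for probability measures $\mu_t$ on $Y_t$ such that
\begin{equation}\label{eq:mixed}
\bigwedge_{i\in I}\phi_i^*\nu_{i,t}=c_I\,\mu_t\quad(|I|=d),\qquad
|\ell|^2\wedge\bigwedge_{i\in I}\phi_i^*\nu_{i,t}=c'_I\,\mu_t\quad(|I|=d-1).
\end{equation}
Here the $\nu_{i,t}$ are viewed as currents with continuous potentials. Since $\beta$ has full support, these identities hold for all $t\in B'$ by continuity. The constant $c_I$ is positive exactly when $\bigwedge_I\phi_i^*dz\neq0$, and $c'_I$ is positive exactly when $\ell\wedge\bigwedge_I\phi_i^*dz\neq0$. Each index $i$ belongs to some $I$ with $c_I>0$, so $\phi_{i*}\mu_t=\nu_{i,t}$.

\step{2} \emph{The form $\ell$ vanishes.}

Otherwise $c'_I>0$ for some $I$, because the $\phi_i^*dz$ span the cotangent space of $Y_t$ at a general point. Choose $K$ so that~\eqref{eq:tight} holds for all the $\nu_{i,t}$, and let $K'=\bigcap_i\phi_i^{-1}(K)$. Then $\mu_t(K')\geq7/10$ for $t$ near $t_0$. On the other hand, $|\ell|^2\leq C\sum_k\phi_k^*|dz|^2$. The image of $\phi_k^*|dz|^2\wedge\bigwedge_I\phi_i^*\nu_{i,t}$ under $\phi_k$ is a fixed multiple of Haar measure. So~\eqref{eq:mixed} gives $\mu_t(K')\to0$ as $t\to t_0$, a contradiction.

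\step{3} \emph{We have $d=1$.}

By Step 2, the only other possibility is $r=3$ and $d=2$. Each component of $Y_t$ is then birational to a translate of an abelian surface in $X_t^3$. Use coordinates $w_i=m_iz+\text{const}$ on the universal covers of the three factors, so that this surface is covered by the plane $w_1+w_2+w_3=0$. Let $\tilde\nu_i$ be the lift of $\nu_{i,t}$ to $\C$, and let $S_i$ be its support.

By~\eqref{eq:mixed}, the three measures $\tilde\nu_i\otimes\tilde\nu_k$, $i<k$, are proportional on this plane. Comparing their supports gives $S_1+S_3\subset-S_2$, hence $S_1-S_1\subset S_2-S_2$. Disintegrating $\tilde\nu_1\otimes\tilde\nu_2$ and $\tilde\nu_2\otimes\tilde\nu_3$ along $w_2$ shows that $\tilde\nu_1$ is invariant under $S_2-S_2$. So $\nu_{1,t}$ is the Haar measure on a coset of a closed subgroup of $J_t$.

The Fourier coefficients of $\nu_{1,t}$ thus have modulus $0$ or $1$, and they are continuous in $t$. Their support is therefore a local system of subgroups. By Lemma~\ref{lem:fourier}, it is all of $H^1(X_t;\Z)$. So $\nu_{1,t}$ is a Dirac mass, a contradiction.

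\step{4} \emph{The currents $A_i=\phi_i^*T_{\bar\theta_i}/\deg\phi_i$ on the surface $Y$ are cohomologous.}

Their classes are nef and isotropic, with $A_i\cdot F=1$. By the Hodge index theorem and by symmetry, it suffices to show that $A_1\cdot A_2=0$. Suppose that $A_1\cdot A_2>0$. By Step 1, $A_1$ and $A_2$ have the same slices $\mu_t$, and
\begin{equation}\label{eq:square}
(A_1-A_2)^2=-2A_1\wedge A_2=-2(A_1\cdot A_2)\,\mu .
\end{equation}
Write $A_1-A_2=[\Delta]+dd^cG$, where $\Delta$ is an $\R$-divisor whose support we may assume to be \'etale over $B'$. On $Y_t$ we have $dd^cG=-\Delta_t$. So, up to a constant factor, $\partial G|_{Y_t}$ is the unique differential $\eta_t$ with simple poles, residue divisor $\Delta_t$ and purely imaginary periods. It depends smoothly on $t$.

In local coordinates $(t,z)$ away from $\Delta$, we can thus write $G=G_0(t,z)+g(t)$, where $G_0$ is smooth and harmonic in $z$. Only the mixed derivative $\partial_z\partial_{\bar t}G_0$ contributes to $(dd^cG)^2$. Hence~\eqref{eq:square} becomes
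\begin{equation}\label{eq:kappa}
|\partial_{\bar t}\eta_t|^2=c\,\beta(t)\,\mu_t,
\end{equation}
where $c>0$ and $\beta(t)$ is the density of $\beta$. We shall compare the powers of the logarithm on the two sides as $t\to t_0$.

Let $D\subset X_{t_0}$ be a small disk around a point of the support of $\nu_{1,t_0}$, chosen outside a suitable finite set. Make a base change $q=\tau^m$ such that, over a punctured $\tau$-disk:
\begin{itemize}
\item the components of $Y_t$ and the points of $\Delta_t$ are single valued;
\item the monodromy of $H_1(Y_t\setminus\Delta_t)$ is unipotent;
\item $\phi_1$ has a section for $z\in D$, which avoids $\Delta$ and is meromorphic along $\tau=0$.
\end{itemize}
This section provides coordinates $(\tau,z)$ on $Y$. Write $\eta_t=\eta^0+\sum c_k(\tau)\omega_k$, where $(\omega_k)$ is an algebraic basis of holomorphic forms on $Y_t$, and $\eta^0$ is a real combination of algebraic families of differentials of the third kind. By the regularity of the Gauss--Manin connection~\cite{De}, the periods of $\eta^0$ and of the $\omega_k$ are polynomials in $\log\tau$ with meromorphic coefficients. By Cramer's rule, the $c_k$ are rational functions of these periods and of their conjugates.

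Along the ray $\tau>0$, each $\partial_{\bar\tau}c_k$ is therefore a rational function of $\log\tau$ with meromorphic coefficients. Since $\partial_{\bar\tau}\eta_t=\sum(\partial_{\bar\tau}c_k)\,\omega_k$, which is not zero by~\eqref{eq:kappa}, we get
\[
\partial_{\bar\tau}\eta_t=\tau^{a}\,|\log\tau|^{e}\,(\kappa(z)+o(1))\,dz
\]
on this ray, with $a,e\in\Z$ and $\kappa$ a non-zero holomorphic function on $D$. In our coordinates, $\mu_t=\nu_{1,t}/\deg\phi_1$ converges to a non-zero measure on $D$. So~\eqref{eq:kappa} shows that the density of $\beta$ is equivalent to a power of $\tau$ times an \emph{even} power of $|\log\tau|$. This contradicts Lemma~\ref{lem:betti}(2).

\step{5} \emph{The map $\psi=\phi_2-\phi_1\colon Y\dashrightarrow J$ is constant on the components of the fibers.}

For $r=2$ this is Step 2, so assume that $r=3$. Let $A$ be the common class of the $A_i$, and set $z_i=\phi_i-\theta_i\in J(\C(Y))\otimes\R$. The curves contracted by $\phi_i$ are orthogonal to $A$, and $\phi_{i*}A=\theta_i$. By Lemma~\ref{lem:variance},
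\[
\norm{z_i}_A^2=2\qquad\text{and}\qquad z_i\perp P_\R .
\]

Let $P'\subset J(\C(Y))$ be the group of points which are algebraic over $\C(B)$. The height $\norm\cdot_A$ extends the height defined by $\theta_i$ over the subfield $\phi_i^*\C(X)$, and $z_i$ is defined over this subfield. By Galois invariance, the pairing of $z_i$ with an element of $P'$ is proportional to its pairing with the trace of that element, which lies in $P$. Hence $z_i\perp P'$.

Now $\ell=0$ means that $\sum m_iz_i\in P'\otimes\R$. It follows that $\norm{\sum m_iz_i}_A=0$. So, modulo null vectors, $z_3=sz_1+(1-s)z_2$ with $s\neq0,1$, and
\[
2=\norm{z_3}_A^2=2-s(1-s)\norm{z_1-z_2}_A^2 .
\]
Thus $\norm{z_1-z_2}_A=0$. In other words, $\psi$ is at distance $0$ from $P_\R$.

A curve $D$ with $A\cdot D>0$ is contracted neither by $\phi_1$ nor by $\phi_2$. So its general point is sent to smooth points of fibers by $\phi_1$ and $\phi_2$, hence also by $\psi$. If $\psi$ were dominant, Lemma~\ref{lem:variance} would show that its squared distance to $P_\R$ is at least $2$. So $\psi$ is not dominant, as claimed.

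\step{6} \emph{Conclusion.}

Let $\sigma_k(t)\in J_t$ be the values of $\psi$ on the components of $Y_t$. By~\eqref{eq:mixed}, translation by any $\sigma_k(t)$ maps $\nu_{1,t}$ to $\nu_{2,t}$. So $\nu_{1,t}$ is invariant under the differences $\sigma_k(t)-\sigma_{k'}(t)$. Let $\Lambda_t$ be the group of characters which are trivial on all these differences throughout a neighborhood of $t$. By analyticity, $\Lambda$ is a local system. By continuity of the slices, it supports the Fourier transform of $\nu_{1,t}$. Lemma~\ref{lem:fourier} then shows that all the differences vanish.

Thus the $\sigma_k$ define a single section $p\in P$, and $\phi_2=p\circ\phi_1$. Step 4 gives $\theta_2=p_*\theta_1$.
\end{proof}

\section{The structure of stabilizers}\label{sec:stab}

\subsection{Limit sets of generic stabilizers}
By a {\bf cusp} we mean the fiber class $F$ of a genus $1$ fibration, that is, a primitive isotropic nef class. We write $P_F$ for its group of translations. A triple of distinct points of $\partial\Hyp$ is {\bf $R$-deep at $F$} if its mutual $d_F$-distances are at least $R$, with the convention $d_F(F,\cdot)=\infty$.

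\begin{lem}\label{lem:deep}
The triples which are not $R$-deep at any cusp form a relatively compact set modulo $\Gamma$.
\end{lem}

\begin{proof}
Normalize such a triple so that $\theta_i\cdot\theta_j=1$ for $i\neq j$. Its center $m=\theta_1+\theta_2+\theta_3$ satisfies $m^2=6$ and $m\cdot\theta_i=2$. By~\eqref{eq:dF}, we have $d_F(\theta_i,\theta_j)\geq(m\cdot F)^{-1}$. So $m\cdot F\geq R^{-1}$ for every cusp $F$. Since $\Gamma$ is a lattice, $m$ stays in a compact set modulo $\Gamma$, and so do the $\theta_i$.
\end{proof}

\begin{pro}\label{pro:limit}
There is a curve $Z\subset X$ such that, for every $x\notin\Gamma(Z)$, the group $H=\Gamma_x$ has the following properties.
\begin{enumerate}[\em (1)]
\item $H$ is torsion free. For every cusp $F$, the stabilizer $H_F$ of $F$ in $H$ is a cyclic subgroup of $P_F$, whose non-trivial elements satisfy $|p|\geq3$.
\item If $H_F$ is non-trivial and $\xi,\xi'\in\Lim(H)\setminus\{F\}$, there is $p\in H_F$ such that $d_F(p_*\xi,\xi')\leq1$.
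\item Every triple of distinct points of $\Lim(H)$ is $3$-deep at some cusp $F$ for which $H_F$ is non-trivial.
\end{enumerate}
\end{pro}

\begin{proof}
\step{1} \emph{Property (1).}

The group $\Gamma$ has finitely many conjugacy classes of elements of finite order, and we put the fixed loci of representatives into $Z$. It has finitely many orbits of cusps, so we may treat one cusp $F$ at a time. The stabilizer of $F$ acts on $B$ through a finite group. We add to $Z$ the singular fibers, and the fibers over the points where this finite group does not act freely. An element of $H_F$ then preserves every fiber and has infinite order or is trivial, so it is a translation. Only finitely many fibers are fixed pointwise by a subgroup of rank $2$ of $P_F$, by~\cite{BC} (see also \cite[Thm. 1.2]{DM}). We add these fibers to $Z$, as well as the fixed loci of the finitely many $p\in P_F$ with $0<|p|<3$.

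\step{2} \emph{Sequences of counterexamples.}

Let $(Z_n)$ be an increasing sequence of curves that exhausts the curves defined over $\overline\bfk$. Consider algebraic points $x_n\notin\Gamma(Z_n)$. Every sequence $(\gamma_n(x_n))$ is then generic. Fix a cusp $F$, and keep the notation of Section~\ref{sec:cusp}.

Suppose that we are given points $\xi_{i,n}\in\Lim(\Gamma_{x_n})\setminus\{F\}$. Write $\xi_{i,n}=(p_{i,n})_*\theta_{i,n}$, with $p_{i,n}\in P$ and $\theta_{i,n}$ in a fixed compact subset of $\partial\Hyp\setminus\{F\}$. Set $x_{i,n}=p_{i,n}^{-1}(x_n)$ and $t_n=\pi(x_n)$, so that
\[
x_{i,n}-x_{k,n}=(p_{k,n}-p_{i,n})(t_n).
\]
By Proposition~\ref{pro:compact}, $\theta_{i,n}$ has a lift $\bar\theta_{i,n}\in\R_+\cK$ whose height vanishes at $x_{i,n}$. After extraction, $\bar\theta_{i,n}\to\bar\theta_i$. We shall extract further subsequences without mention.

\step{3} \emph{Property (2).}

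If (2) fails for every choice of $Z$, we get points $x_n$, $\xi_{1,n}$, $\xi_{2,n}$ as in Step~2 which violate it, and non-zero elements $b_n\in P\cap\Gamma_{x_n}$. By genericity, $|b_n|\to\infty$. The height of $b_{n*}\bar\theta_{i,n}$ also vanishes at $x_{i,n}$. By Lemmas~\ref{lem:small} and~\ref{lem:betti}, each sequence $(x_{i,n})$ has bounded height, and its heights for $\bar\theta_i$ and for a Betti class tend to $0$. In particular, by~\eqref{eq:NT}, the numbers $|x_{1,n}-x_{2,n}|_{t_n}$ are bounded, and $|u(t_n)|_{t_n}\leq C|u|$ for $u\in P_\R$.

Write $p_{2,n}-p_{1,n}=s_nb_n+v_n$ in $P_\R$, with $v_n\perp b_n$. Since $b_n(t_n)=0$, we have $v_n(t_n)=x_{1,n}-x_{2,n}$. If $|v_n|\to\infty$, the limits of $b_n/|b_n|$ and $v_n/|v_n|$ contradict Theorem~\ref{thm:DM}. So we may assume that $v_n\to v$, and Proposition~\ref{pro:fiber} applies with coefficients $(1,-1)$. If $p$ is the translation that it provides, then $p'_n=p_{2,n}+p-p_{1,n}$ fixes $x_n$, and
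\[
d_F(p'_{n*}\xi_{1,n},\xi_{2,n})=d_F(p_*\theta_{1,n},\theta_{2,n})\longrightarrow0 .
\]
This is a contradiction.

\step{4} \emph{There are $R\geq3$ and $Z$ such that, for $x\notin\Gamma(Z)$, if $\Lim(H)$ contains a triple which is $R$-deep at $F$, then $H_F$ is non-trivial.}

A limit set with three points is perfect, so we need only consider triples that do not contain $F$. If the assertion fails, we get points as in Step~2, with $i\in\{1,2,3\}$, such that $|p_{i,n}-p_{k,n}|\to\infty$ for $i\neq k$ and $P\cap\Gamma_{x_n}$ is trivial. The height of $(p_{k,n}-p_{i,n})_*\bar\theta_{k,n}$ vanishes at $x_{i,n}$. As in Step~3, each sequence $(x_{i,n})$ has bounded height, and its heights for $\bar\theta_i$ and for a Betti class tend to $0$.

Set $a_n=p_{2,n}-p_{1,n}$ and $b_n=p_{3,n}-p_{1,n}$, numbered so that $|a_n|\leq|b_n|$. Write $a_n=s_nb_n+v_n$, with $v_n\perp b_n$ and $|s_n|\leq1$. The N\'eron--Tate heights of $a_n(t_n)$ and $b_n(t_n)$ are bounded, hence so is that of $v_n(t_n)$. Theorem~\ref{thm:DM} again shows that $(v_n)$ is bounded. With $s_n\to s$ and $v_n\to v$, we obtain
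\[
\left|(1-s)\,x_{1,n}-x_{2,n}+s\,x_{3,n}-v(t_n)\right|_{t_n}\longrightarrow0 .
\]
Apply Proposition~\ref{pro:fiber}, omitting one of the points if its coefficient is zero. We get $i\neq k$ and $p\in P$ such that $p_{k,n}+p-p_{i,n}$ fixes $x_n$ for infinitely many $n$. This translation is non-zero for large $n$, a contradiction.

\step{5} \emph{Property (3).}

Let $R$ be as in Step 4. By Lemma~\ref{lem:deep} and Theorem~\ref{thm:thick}, we can enlarge $Z$ so that every triple of $\Lim(H)$ is $R$-deep at some cusp. Step 4 then gives (3).
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:A}}
If $\rho\leq2$, then $\Aut(X)$ is virtually cyclic, and it suffices to remove the fixed points of elements of finite order. So assume that $\rho\geq3$, and let $Z$, $x$ and $H$ be as in Proposition~\ref{pro:limit}. If $H$ is elementary, it is cyclic by (1).

Assume that $H$ is non-elementary, and call a cusp $F$ \emph{active} if $H_F$ is non-trivial. Active cusps lie in $\Lim(H)$. By (3) there is one, hence there are infinitely many. Choose distinct active cusps $F$ and $F'$ for which the positive integer $F\cdot F'$ is minimal. For any other active cusp $F_0$, minimality gives
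\begin{equation}\label{eq:minimal}
d_{F_0}(F,F')^2=\frac{F\cdot F'}{(F\cdot F_0)(F'\cdot F_0)}\leq1 .
\end{equation}
So a triple containing $F$ and $F'$ cannot be $3$-deep at an active cusp other than $F$ or $F'$. Set $H'=\langle H_F,H_{F'}\rangle$.

\step{1} \emph{Every active cusp lies in the $H'$-orbit of $F$ or of $F'$.}

Let $F''\neq F,F'$ be active. By (3), the triple $(F,F',F'')$ is $3$-deep at $F$ or at $F'$, say at $F$. By (2), there is $p\in H_F$ with $d_F(p_*F'',F')\leq1<d_F(F'',F')$. Since $p_*F''\cdot F=F''\cdot F$, Equation~\eqref{eq:dF} shows that
\[
p_*F''\cdot(F+F')<F''\cdot(F+F').
\]
These are positive integers, so after finitely many such moves we reach $F$ or $F'$.

\step{2} \emph{We have $H=H'$.}

By Step 1, it suffices to show that no $h\in H$ maps $F$ to $F'$. Suppose that $h_*F=F'$. By (2), after composing $h$ with an element of $H_{F'}$, we may assume that $d_{F'}(h_*F',F)\leq1$. The pair $(F',h_*F')$ is also minimal. If $h_*F'\neq F$, we apply~\eqref{eq:minimal} to both pairs and find that the triple $(F,F',h_*F')$ is $3$-deep at $F'$, which is false. So $h$ exchanges $F$ and $F'$. It then fixes the ample class $F+F'$ and has finite order, contradicting (1).

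\step{3} \emph{The product is free.}

The set $\Omega'=\{\xi\;;\;\xi\cdot F'<\xi\cdot F\}$ is the $d_F$-ball of center $F'$ and radius $(F\cdot F')^{-1/2}\leq1$. By (1), every non-trivial element of $H_F$ maps it into $\Omega=\{\xi\;;\;\xi\cdot F<\xi\cdot F'\}$. Symmetrically, non-trivial elements of $H_{F'}$ map $\Omega$ into $\Omega'$. By the ping-pong lemma, $H=H_F\star H_{F'}\simeq\Z\star\Z$.\qed

\begin{rem}\label{rem:thin}
For any curve $Z$ defined over $\overline\bfk$, there are algebraic points outside $\Gamma(Z)$. Indeed, choose a prime of good reduction for $X$, $\Gamma$ and $Z$, with uniformizer $\varpi$. The multiplicities of the reductions of the curves $\gamma(Z)$ are bounded by a constant $M$. In \'etale coordinates $(s,s')$ at a point of the special fiber, consider the point $(\varpi^{1/m},\varpi^{1/n})$, where $m,n>M$ are coprime. An integral power series vanishing at this point reduces to an element of the ideal $(s^m,s'^n)$. So the point lies on no $\gamma(Z)$. Since $Z$ can be enlarged at will, the algebraic points outside $\Gamma(Z)$ are Zariski dense.
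\end{rem}

\subsection{Open problems}
Our proofs use a number field of definition, and they give no bound on the degree of $Z$. Nor do they identify the curves which $Z$ must contain. This is a dynamical Manin--Mumford problem; for H\'enon maps, see \cite{DF,GZ}.

It would also be interesting to extend Theorem~\ref{mthm:A} to all non-Kummer K3 surfaces. The absence of smooth rational curves was used in two ways. In Theorem~\ref{thm:thick}, it ensures that the circle through three limit points consists of limit points. In Section~\ref{sec:cusp}, it makes all fibers irreducible.

\end{document}
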